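\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathsf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Epi}{\mathsf{Epi}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Spectral gap for random generators]{Spectral gap for random generators of products of finite groups of Lie type}
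\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated Cartesian product of finite simple groups of Lie type of bounded rank. We prove that almost every generating $n$-tuple of $G$ has a spectral gap when $n$ is large enough. The estimates do not depend on the number of factors. The same method shows that a bounded number of random elements make the groups $\SL_m(\Z/N\Z)$ into expanders, simultaneously for all square-free $N$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Random generators}
Let $\F_n$ be the free group with basis $a_1,\dots,a_n$, and let $G$ be a compact group. We identify $\Hom(\F_n;G)$ with $G^n$ and endow it with the Haar probability measure $\PP$; expectations are denoted by $\EE$. The homomorphisms with dense image form the subset $\Epi(\F_n;G)$. For $\rho\in\Hom(\F_n;G)$ and an irreducible unitary representation $\pi$ of $G$, set
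\[
\kappa(\rho,\pi)=\min_{\|v\|=1}\ \max_{1\le j\le n}\|\pi(\rho(a_j))v-v\|,
\qquad
\kappa(\rho)=\inf_{\pi\neq 1}\kappa(\rho,\pi).
\]
We say that $\rho$ has a {\bf spectral gap} if $\kappa(\rho)>0$. This property is invariant under $\Aut(\F_n)$. It implies that the Cayley graphs of the finite continuous quotients of $G$, with respect to the $\rho(a_j)$, are expanders: their normalized second eigenvalue is at most $1-\kappa(\rho)^2/2n$.

Does almost every $\rho\in\Epi(\F_n;G)$ have a spectral gap? For $G=\SU(2)$, this is a conjecture of Gamburd, Jakobson and Sarnak~\cite{GJS}, for which zero-one laws are known~\cite{Fisher,PS}. For profinite groups, it is a probabilistic form of the question of Lubotzky and Weiss~\cite{LW} on how expansion depends on the generators. The basic arithmetic example is $\prod_p\SL_m(\Z/p\Z)$, where one asks for super-approximation, over square-free moduli, for random generators. We give a positive answer in this case, and for all finitely generated products of simple groups of Lie type of bounded rank, as soon as $n$ is large.

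\subsection{Stabilization of the spectral gap}

\begin{mthm}\label{thm:A}
Given $r,d\ge1$, there are positive constants $n_0$, $c_0$, $\eps_0$ with the following property. Let $G$ be a finite or infinite Cartesian product of finite simple groups of Lie type of rank $\le r$. If $G$ is topologically generated by $d$ elements and $n\ge n_0$, then
\begin{enumerate}[\rm (1)]
\item $\PP(\Epi(\F_n;G))\ge 1/2$, and almost every $\rho\in\Epi(\F_n;G)$ has a spectral gap;
\item $\PP\big(\rho\in\Epi(\F_n;G)\text{ and }\kappa(\rho)<\eps\big)\le c_0\,\eps$ for every $\eps>0$;
\item if all factors of $G$ have order $\ge x$, then $\PP(\kappa(\rho)<\eps_0)\le c_0/x$.
\end{enumerate}
\end{mthm}

Repeated factors are allowed. The assumption on the number of generators is of course necessary.

\begin{mthm}\label{thm:B}
Let $m\ge2$ and $k\ge1$, and let $\Lambda$ be a commutative ring generated by $e$ elements. Assertions {\rm (1)} to {\rm (3)} hold for
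\[
G=\prod_{\mm}\SL_m(\Lambda/\mm^k),
\]
where $\mm$ runs over any set of maximal ideals of $\Lambda$, with constants that depend only on $(m,k,e)$.
\end{mthm}

Thus, for $n$ large, almost every generating $n$-tuple of $\SL_m(\widehat\Z)$ yields a family of expanders modulo all integers which are free of $(k+1)$-th powers. One may also take $\Lambda=\mathbf F_p[t]$, with no condition on the degrees of the prime factors of the modulus.

Let us compare this with earlier work. By the Alon--Roichman theorem~\cite{AR}, $O(\log|G|)$ random elements of any finite group $G$ give an expander. Two elements suffice for $\SL_2(\Z/p\Z)$, by Bourgain and Gamburd~\cite{BG}, and for simple groups of bounded rank, by Breuillard, Green, Guralnick and Tao~\cite{BGGT}. Sabatini~\cite{Sabatini} proved that $1+\lfloor1/\delta\rfloor$ elements suffice if all non-trivial irreducible representations have dimension $\ge|G|^\delta$; for a product, this assumption bounds the number of factors. Products of two groups are studied in~\cite{SGS}. Powers of a single simple group are considered by Jezernik~\cite{Jezernik} and by Lubotzky and Shomroni~\cite{LS}, and we claim no priority for that special case. To our knowledge, Theorem~\ref{thm:B} is new already for $m=2$, $k=1$ and $\Lambda=\Z$.

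For \emph{fixed} generators with rational entries, expansion modulo composite numbers is established in~\cite{BGS,Varju,SGV,BV,SG}. These proofs start from the fact that a word of length $\ll\log N$ has entries smaller than $N$. Random residues have no such small lifts. The usual substitute is that a non-trivial word of length $L$ vanishes at a random point modulo $p$ with probability $O(L/p)$. But if $N$ is the product of the primes up to $x$, the relevant length $\log N$ is about $x$, and this estimate gives no power saving. This is the difficulty we have to overcome.

\subsection{Redundancy}
Our argument loosely resembles that of Cantat, Dupont and Martin-Baillon~\cite{CDM}, who describe the dynamics of $\Aut(\F_n)$ on $\Hom(\F_n;G)$ for compact Lie groups and large $n$. They show that long tuples are redundant, by a recursion of bounded length in which each round consumes a fixed number of generators. They then freeze one part of the tuple and let the spare generators move, which forces rigidity. In our recursion, each round freezes the generators already used and spends two spare ones. It multiplies the length of the words we control by a factor of order $R$, while only polynomials of degree $O(R)$ in the new generators have to be examined.

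For a finitely supported element $A=\sum A(w)w$ of a real group algebra, let $\|A\|_1$ and $\|A\|_2$ be the $\ell^1$ and $\ell^2$ norms of its coefficients. Let $\|A\|$ be the supremum of its operator norms in all unitary representations. The parameter $q$ of a group of Lie type is defined in Section~\ref{par:lie}.

\begin{mthm}\label{thm:C}
For all integers $s,R\ge1$, there is an element $A_{s,R}\in\R[\F_{2s}]$ with the following properties.
\begin{enumerate}[\rm (1)]
\item $\|A_{s,R}\|\le1$, $\ \|A_{s,R}\|_2\le\exp(-R^s)$, and $\|A_{s,R}\|_1\le\exp(2(5000R)^s)$.
\item Given $s$ and $\eta>0$, there are $\eps>0$ and $R_0$ such that, for $R\ge R_0$ and every unit vector $v$ in a unitary representation of $\F_{2s}$,
\[
\max_j\|a_jv-v\|\le\eps\quad\Longrightarrow\quad\|A_{s,R}v-v\|\le\eta.
\]
\item Let $S$ be a finite group of Lie type of rank $\le r$ and parameter $q\ge R^2$. If $w\ne w'$ are in the support of $A_{s,R}$ and $\rho$ is uniform in $\Hom(\F_{2s};S)$, then
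\[
\PP(\rho(w)=\rho(w'))\le c(r)\,s\,q^{-1/2}.
\]
\end{enumerate}
\end{mthm}

The words in~(3) have length of order $R^s$, which may be an arbitrarily large power of $q$. With this result in hand, Theorems~\ref{thm:A} and~\ref{thm:B} follow from a trace computation in the spirit of Sarnak and Xue~\cite{SX}. No product theorem is needed. The only substantial external input is a character estimate of Gluck.

In Section~\ref{par:applications} we deduce that every $d$-generated product of finite simple groups of Lie type, of arbitrary ranks, has an expanding generating set whose size and gap depend only on $d$.

Our value of $n_0$ is large and certainly not optimal. The conjecture for $\SU(2)$, and its analogue for $\SL_m(\Z_p)$, are not settled here: the constants of Theorem~\ref{thm:B} depend on $k$.

\section{Finite groups}

\subsection{Groups of Lie type}\label{par:lie}
We refer to~\cite{MT} for the standard facts used in this section. Let $\mathbf S$ be a simply connected, almost simple algebraic group over $\overline{\mathbf F}_p$, and let $\sigma$ be a Steinberg endomorphism. Fix a $\sigma$-stable Borel subgroup and a $\sigma$-stable maximal torus $\mathbf T$ in it. There are a real number $q>1$ and an integer $f\in\{1,2,3\}$ such that $q^f$ is a power of $p$ and $\sigma^f$ acts on $\mathbf T$ by $t\mapsto t^{q^f}$. We set $\tilde S=\mathbf S^\sigma$ and $S=\tilde S/Z(\tilde S)$, and call $S$ a group of Lie type of {\bf parameter} $q$. Its rank is that of $\mathbf S$.

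For the Suzuki and Ree groups, $q^2$ is an odd power of $2$ or $3$. The center of $\tilde S$ is central in $\mathbf S$, and $\tilde S$ is perfect when $q\ge4$. In this section, $c$ denotes positive constants that depend only on a bound $r$ for the rank.

\begin{thm}[Gluck~\cite{Gluck}]\label{thm:gluck}
If $\chi$ is a non-trivial irreducible character of $\tilde S$ and $x\in\tilde S$ is not central, then $|\chi(x)|\le c\,q^{-1/2}\chi(1)$.
\end{thm}

Gluck states this for non-linear characters. Linear ones occur only for $q<4$, where the bound is trivial.

\begin{lem}\label{lem:fixed}
Suppose that $S$ acts transitively on a set $\Omega$ with more than one point. Then $1/|\Omega|\le cq^{-1/2}$, and every $x\ne1$ in $S$ fixes a proportion at most $cq^{-1/2}$ of $\Omega$.
\end{lem}

\begin{proof}
For a non-trivial irreducible character $\chi$ of $S$, orthogonality and Theorem~\ref{thm:gluck} give $1\le\chi(1)^2(|S|^{-1}+c^2/q)$. Hence $1/\chi(1)\le cq^{-1/2}$, with a new constant. The permutation character is the sum of the trivial character, taken once, and of at least one non-trivial irreducible character. Both assertions follow.
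\end{proof}

\subsection{Admissible groups}
Let $C\ge 1$ be an integer. We call a non-trivial finite group $K$ {\bf $C$-admissible} if either $|K|\le C$, or $K$ surjects onto a group $S$ of Lie type, of rank $\le C$ and parameter $q$, in such a way that
\begin{equation}\label{eq:admissible}
|K|\le q^C\qquad\text{and}\qquad|\chi(x)|\le Cq^{-1/2}\chi(1)
\end{equation}
for every non-trivial irreducible character $\chi$ of $K$ and every $x$ with non-trivial image in $S$.

\begin{eg}\label{eg:simple}
By Theorem~\ref{thm:gluck}, the simple groups of Lie type of rank $\le r$ are $C$-admissible for some $C=C(r)$.
\end{eg}

\begin{eg}\label{eg:ring}
In the setting of Theorem~\ref{thm:B}, the group $K=\SL_m(\Lambda/\mm^k)$ is $C$-admissible for some $C=C(m,k,e)$.

Indeed, $\Lambda/\mm$ is a finite field $\Fq$ and $\dim_{\Fq}\mm/\mm^2\le e+1$. This gives $|K|\le q^C$, and we may assume $q\ge4$. Take $S=\mathsf{PSL}_m(\Fq)$. Let $\chi$ be a non-trivial irreducible character, and let $j$ be the least integer such that $\chi$ factors through $\SL_m(\Lambda/\mm^j)$. If $j=1$, we apply Theorem~\ref{thm:gluck}.

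If $j\ge2$, restrict $\chi$ to the last congruence kernel $M\simeq\mathfrak{sl}_m(\Fq)\otimes\mm^{j-1}/\mm^j$, on which $K$ acts through $S$. By Clifford theory, the representation is a sum of subspaces of equal dimension, indexed by an $S$-orbit $\Omega$ of non-trivial characters of $M$ and permuted accordingly by $K$. So $|\chi(x)|/\chi(1)$ is at most the proportion of $\Omega$ fixed by $x$. By Lemma~\ref{lem:fixed}, it remains to see that $|\Omega|>1$. This holds because the elements $gXg^{-1}-X$ generate $\mathfrak{sl}_m(\Fq)$ additively. Diagonal matrices $g$ produce every $yE_{ab}$ with $y\in\Fq$ and $a\neq b$, and the pair $g=1+E_{ab}$, $X=yE_{ba}$ produces $y(E_{aa}-E_{bb}-E_{ab})$.
\end{eg}

\subsection{Words with constants}
Let $t_1,t_2$ be two letters. A {\bf non-backtracking word} of length $L\ge0$ over $S$ is an expression
\[
W=g_0\,x_1\,g_1\,x_2\cdots x_L\,g_L,
\]
where $g_j\in S$, $x_j\in\{t_1^{\pm1},t_2^{\pm1}\}$, and $x_{j+1}\ne x_j^{-1}$ for all $1\le j<L$, whatever the value of $g_j$. The next lemma combines the classical use of proximal elements with a count of the roots of a polynomial, as in~\cite{BGGT}. Backtracking has to be excluded, because some groups of Lie type satisfy identities with constants of bounded length~\cite{BST}.

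\begin{lem}\label{lem:words}
Let $W=g_0x_1\cdots$ and $W'=g_0'x_1'\cdots$ be non-backtracking words over $S$, of lengths $L\ge1$ and $L'\le L$. Assume that $L'=0$ or that $(g_0,x_1)\ne(g_0',x_1')$. If $t_1,t_2$ are independent and uniform in $S$, then
\[
\PP(W=W')\le c\,(L/q+q^{-1/2}).
\]
\end{lem}

\begin{proof}
We lift the constants and the variables to $\tilde S$.

\smallskip
\emph{Step 1.-- A one-parameter subgroup.}
Let $\lambda$ be the sum of the positive coroots, and consider the cocharacter
\[
\tau(z)=\prod_{i=0}^{f-1}\sigma^i(\lambda(z)).
\]
The endomorphism $\sigma$ permutes the simple roots, up to positive factors of size at most $cq$. Hence $0<\langle\alpha,\tau\rangle\le cq^{f-1}$ for every simple root $\alpha$. If $z\in\mathbf F_{q^f}^\times$, then $\sigma^f(\lambda(z))=\lambda(z)$, so that $\tau(z)\in\tilde S$.

Let $V$ be the irreducible $\mathbf S$-module attached to a fundamental weight. Let $e_+$ and $e_-$ span its highest and lowest weight spaces, and let $e_\pm^*$ be the corresponding coordinate forms. On $V$, the operators $\tau(z)^{\pm1}$ are Laurent polynomials in $z$, with exponents of absolute value at most $cq^{f-1}$. The leading coefficient of $\tau(z)^{\pm1}$ is the rank one projector $\xi\mapsto e_\pm^*(\xi)e_\pm$.

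We have $e_+^*(ue_+)\neq0$ when $u$ is in the open Bruhat cell. By the Bruhat decomposition of $\tilde S$, this cell contains a proportion at least $1-c/q$ of $\tilde S$. The longest element of the Weyl group has a representative in $\tilde S$, which exchanges the lines of $e_+$ and $e_-$. Therefore, for $u$ uniform in $\tilde S$ and all signs $\epsilon,\epsilon'$,
\begin{equation}\label{eq:cell}
\PP\big(e_\epsilon^*(ue_{\epsilon'})=0\big)\le c/q.
\end{equation}
Moreover, the lines of $e_+$ and $e_-$ are two distinct points of one $S$-orbit $\Omega$ in the projective space of $V$.

\smallskip
\emph{Step 2.-- Leading coefficients.}
Choose four uniform elements $u_x\in\tilde S$, one for each $x\in\{t_1^{\pm1},t_2^{\pm1}\}$, and a uniform element $z\in\mathbf F_{q^f}^\times$, all independent. Let $\epsilon(x)=\pm1$ be the exponent of the letter $x$. The formula
\[
x=u_x\,\tau(z)^{\epsilon(x)}\,u_{x^{-1}}^{-1}
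\]
is compatible with inversion, and it makes $t_1,t_2$ independent and uniform.

Write $\epsilon_j=\epsilon(x_j)$. Then $We_+$ is a Laurent polynomial in $z$, whose coefficient of highest possible degree is the vector $g_0u_{x_1}e_{\epsilon_1}$ multiplied by
\[
e_{\epsilon_L}^*\big(u_{x_L^{-1}}^{-1}g_Le_+\big)\prod_{j=1}^{L-1}e_{\epsilon_j}^*\big(u_{x_j^{-1}}^{-1}\,g_j\,u_{x_{j+1}}e_{\epsilon_{j+1}}\big).
\]
Since $x_{j+1}\neq x_j^{-1}$, each group element in this product is uniform. By~\eqref{eq:cell}, the product is non-zero outside an event of probability $cL/q$. The same applies to $W'$. If $L'=0$, the leading coefficient of $W'e_+$ is simply $g_0'e_+$.

\smallskip
\emph{Step 3.-- Conclusion.}
The line of $g_0u_{x_1}e_{\epsilon_1}$ is uniform in $\Omega$. If $L'=0$ or $x_1\ne x_1'$, it is independent of the corresponding line for $W'$. If $x_1=x_1'$, the two lines agree only when $g_0^{-1}g_0'$, which is non-trivial in $S$, fixes the uniform point $u_{x_1}[e_{\epsilon_1}]$ of $\Omega$. In all cases, Lemma~\ref{lem:fixed} shows that they agree with probability at most $cq^{-1/2}$.

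Outside these exceptional events, which depend only on the $u_x$, the Laurent polynomial $We_+\wedge W'e_+$ is non-zero. It therefore vanishes for at most $cLq^{f-1}$ of the $q^f-1$ values of $z$. Finally, it does vanish whenever $W=W'$ in $S$, since the center acts on $V$ by scalars.
\end{proof}

\section{A redundancy theorem}

In this section we prove Theorem~\ref{thm:C}. We fix $R\ge1$ and set $N=5000R$. The length of an element $w$ of $\F_2=\langle t_1,t_2\rangle$ is denoted by $|w|$.

\subsection{Two lemmas}
The first lemma is the usual amplification by a majority polynomial, followed by a truncation.

\begin{lem}\label{lem:filter}
There is an element $\Phi\in\R[\F_2]$, supported on $\{R\le|w|\le N\}$, such that
\begin{enumerate}[\rm (1)]
\item $\|\Phi\|\le1$, $\ \|\Phi\|_2\le e^{-R}$, and $\|\Phi\|_1\le e^N$;
\item $\|\Phi v-v\|\le13\max_j\|t_jv-v\|+2e^{-3R}$ for every unit vector $v$ in a unitary representation of $\F_2$.
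\end{enumerate}
\end{lem}

\begin{proof}
Set $X=\frac12+\frac18(t_1+t_1^{-1}+t_2+t_2^{-1})$. It is self-adjoint, with spectrum in $[0,1]$ in every unitary representation. By Kesten's theorem~\cite{Kesten}, its spectrum in the regular representation is bounded by $\frac12+\frac{\sqrt3}4<0.94$.

For $x\in[0,1]$, let $\varphi(x)$ be the probability of at most $N/25$ failures in $N$ independent trials, each of which succeeds with probability $x$. This is a polynomial of degree at most $N$. Markov's inequality gives $0\le1-\varphi(x)\le25(1-x)$. Hoeffding's inequality gives $\varphi(x)\le e^{-N/1250}=e^{-4R}$ for $x\le0.94$. By the spectral theorem,
\[
\|\varphi(X)\|\le1,\qquad\|\varphi(X)\|_2\le e^{-4R},\qquad\|\varphi(X)v-v\|\le\tfrac{25}2\max_j\|t_jv-v\|.
\]

Let $Y$ be the part of $\varphi(X)$ supported on $\{|w|<R\}$. This set has at most $4^R$ elements, so $\|Y\|\le\|Y\|_1\le2^Re^{-4R}\le e^{-3R}$. Define
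\[
\Phi=(\varphi(X)-Y)/(1+e^{-3R}).
\]
Then $\|\Phi\|\le1$, $\|\Phi\|_2\le e^{-4R}$ and $\|\Phi-\varphi(X)\|\le2e^{-3R}$. The bound on $\|\Phi\|_1$ follows from the Cauchy--Schwarz inequality, since the ball of radius $N$ has at most $e^{2N}$ elements.
\end{proof}

The second lemma is due to Bo\.zejko~\cite{Bozejko}, and extends a construction of Haagerup. It will allow us to replace the generators by contractions without creating any backtracking. We include its short proof.

\begin{lem}\label{lem:dilation}
Let $V_{t_1},V_{t_2}$ be contractions of a Hilbert space $H$. Set $V_{t_j^{-1}}=V_{t_j}^*$, and $V_w=V_{x_1}\cdots V_{x_L}$ for every reduced word $w=x_1\cdots x_L$. There are a unitary representation $U$ of $\F_2$ on a Hilbert space $H'$ and an isometry $J\colon H\to H'$ such that $J^*U_wJ=V_w$ for all $w\in\F_2$.
\end{lem}

\begin{proof}
Let $E_w$, for $w\in\F_2$, be the inclusions of the summands of $\bigoplus_{w}H$. Enumerate $\F_2$ by non-decreasing length. Set $J_1=E_1$ and, when $w=w_0x$ is reduced with last letter $x$,
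\[
J_w=J_{w_0}V_x+E_w(1-V_x^*V_x)^{1/2}.
\]
We check by induction that $J_y^*J_w=V_{y^{-1}w}$. For $y=w$, we get $V_x^*V_x+1-V_x^*V_x=1$. If $y$ precedes $w$, the geodesic from $y$ to $w$ in the Cayley tree passes through $w_0$, so $J_y^*J_w=V_{y^{-1}w_0}V_x=V_{y^{-1}w}$. The remaining case follows by taking adjoints.

This kernel is invariant under left translations. Hence $U_y(J_w\xi)=J_{yw}\xi$ defines a unitary representation on the closed span $H'$ of the spaces $J_wH$. Take $J=J_1$.
\end{proof}

\subsection{Description of the recursion}
Start with the trivial group $\F_0$ and $A_0=1$. Suppose that $A=A_{s-1}\in\R[\F_{2s-2}]$ has been constructed. Write $\F_{2s}=\F_{2s-2}\star\langle t_1,t_2\rangle$, where $t_1=a_{2s-1}$ and $t_2=a_{2s}$ are the two spare generators. Put
\[
V_{t_j}=t_jAt_j,\qquad V_{t_j^{-1}}=t_j^{-1}A^*t_j^{-1},
\]
where $A^*=\sum A(b)b^{-1}$. Define $V_w$ for reduced words as in Lemma~\ref{lem:dilation}, and set
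\[
A_s=\sum_{w\in\F_2}\Phi(w)\,V_w.
\]
Expanding, $A_s$ is a linear combination of the words
\begin{equation}\label{eq:support}
(x_1b_1^{\epsilon(x_1)}x_1)(x_2b_2^{\epsilon(x_2)}x_2)\cdots(x_Lb_L^{\epsilon(x_L)}x_L),
\end{equation}
with coefficients $\Phi(x_1\cdots x_L)A(b_1)\cdots A(b_L)$. Here $x_1\cdots x_L$ is reduced, $R\le L\le N$, and the $b_j$ are in the support of $A$. No cancellation occurs in~\eqref{eq:support}, so distinct sequences $(x_j,b_j)$ give distinct elements of $\F_{2s}$. We shall see that $A_{s,R}:=A_s$ satisfies Theorem~\ref{thm:C}.

\subsection{Proof of the recursion}\label{par:recursion}

\subsubsection*{Assertion \rm (1)}
Fix a unitary representation of $\F_{2s}$. Since $\|A\|\le1$, the $V_{t_j}$ act as contractions. By Lemma~\ref{lem:dilation}, $A_s$ acts as $J^*U(\Phi)J$. Thus $\|A_s\|\le1$. From the description of the coefficients, and since $\|A\|_2\le1$,
\[
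\|A_s\|_2\le\|\Phi\|_2\,\|A\|_2^R,\qquad\|A_s\|_1\le\|\Phi\|_1\max(1,\|A\|_1)^N.
\]
By induction, $\|A_s\|_2\le\exp(-R^s)$ and $\log\|A_s\|_1\le N+\dots+N^s\le2N^s$.

\subsubsection*{Assertion \rm (2)}
Suppose that all generators move $v$ by at most $\eps$, and set $\eta_s=\|A_sv-v\|$, so that $\eta_0=0$. We have $\|V_{t_j}v-v\|\le2\eps+\eta_{s-1}$, and therefore
\[
\|U_{t_j}Jv-Jv\|^2=2-2\,\mathrm{Re}\langle V_{t_j}v,v\rangle\le2(2\eps+\eta_{s-1}).
\]
Lemma~\ref{lem:filter}, applied to $Jv$, gives
\[
\eta_s\le\|U(\Phi)Jv-Jv\|\le13\sqrt{2(2\eps+\eta_{s-1})}+2e^{-3R}.
\]
For fixed $s$, the resulting bound on $\eta_s$ tends to $0$ as $\eps\to0$ and $R\to\infty$, uniformly in the representation.

\subsubsection*{Assertion \rm (3)}
Let $p_s$ be the maximum of $\PP(\rho(w)=\rho(w'))$ over the pairs of distinct words in the support of $A_s$, with $p_0=0$. Take two such words, given by sequences $(x_j,b_j)$ and $(x'_j,b'_j)$. After cancelling their common initial brackets in~\eqref{eq:support}, we may assume that one of them is empty or that $(x_1,b_1)\ne(x_1',b_1')$.

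Now freeze the restriction of $\rho$ to $\F_{2s-2}$. The two words become non-backtracking words over $S$, of length at most $2N$, in the independent uniform variables $\rho(t_1),\rho(t_2)$. If one of them is empty, or if $x_1\ne x_1'$, Lemma~\ref{lem:words} applies directly. Otherwise $b_1\ne b_1'$, and we also cancel the letter $x_1$. The words then start with the constants $\rho(b_1)^{\epsilon(x_1)}$ and $\rho(b_1')^{\epsilon(x_1)}$. These are distinct outside an event of probability at most $p_{s-1}$, and then Lemma~\ref{lem:words} applies again. As $q\ge R^2$, we obtain
\[
p_s\le p_{s-1}+c(2N/q+q^{-1/2})\le p_{s-1}+c(r)\,q^{-1/2}.
\]
This completes the proof of Theorem~\ref{thm:C}.

\begin{rem}
Only one block, the first at which the two words differ, has to be non-trivial in $S$. The other blocks are arbitrary constants. This is why the error probabilities add up over the $s$ rounds, instead of being multiplied by $R$ at each round.
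\end{rem}

\section{Spectral gap}

\begin{thm}\label{thm:general}
Let $C,D\ge1$ be integers. Let $G=\prod_{i\in I}G_i$ be a product of $C$-admissible groups such that
\begin{equation}\label{eq:count}
\mathrm{card}\{i\;;\;|G_i|\le x\}\le x^D\qquad\text{for all }x\ge1.
\end{equation}
Then Assertions {\rm (1)} to {\rm (3)} of Theorem~\ref{thm:A} hold for $G$, with constants that depend only on $C$ and $D$.
\end{thm}

In this section, constants depend only on $C$ and $D$. Every irreducible representation of $G$ is a finite tensor product $\pi=\bigotimes_{i\in I(\pi)}\pi_i$ of non-trivial irreducible representations of some of the factors. We define its {\bf height} by
\[
h(\pi)=\sum_{i\in I(\pi)}\log|G_i|.
\]
The dimensions of the irreducible representations of $G_i$ have sum at most $|G_i|$. Moreover $\sum_i|G_i|^{-D-2}\le\sum_{j\ge2}j^{-2}<1$, by~\eqref{eq:count}. Hence
\begin{equation}\label{eq:zeta}
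\sum_\pi\dim(\pi)\,e^{-(D+3)h(\pi)}\le\prod_i\big(1+|G_i|^{-D-2}\big)\le3.
\end{equation}

\subsection{A trace estimate}
Fix $s=2CD+1$, and define $\alpha\in(0,1)$ by $4(5000\alpha)^s=1/(12C)$. To a representation $\pi$ of height $h$ we attach
\[
R=\lfloor\alpha h^{1/s}\rfloor,\qquad A=A_{s,R}.
\]
For $\rho\in\Hom(\F_{2s};G)$, set $B=\sum_wA(w)\,\pi(\rho(w))$. We denote the Hilbert--Schmidt norm by $\|\cdot\|_\HS$.

\begin{lem}\label{lem:trace}
There is a constant $\gamma>0$ such that $\EE\|B\|_\HS^2\le e^{-\gamma h}\dim(\pi)$ whenever $h$ is large enough.
\end{lem}

\begin{proof}
The components $\rho_i\in\Hom(\F_{2s};G_i)$ of $\rho$ are independent and uniform. So, with $\chi_i$ the character of $\pi_i$,
\begin{equation}\label{eq:trace}
\frac{\EE\|B\|_\HS^2}{\dim(\pi)}=\sum_{w,w'}A(w)A(w')\prod_{i\in I(\pi)}\frac{\EE\,\chi_i(\rho_i(w^{-1}w'))}{\chi_i(1)}.
\end{equation}
The terms with $w=w'$ contribute $\|A\|_2^2\le\exp(-2R^s)\le\exp(-2(\alpha/2)^sh)$.

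Let $I'$ be the set of $i\in I(\pi)$ with $|G_i|\ge R^{2C}$. By~\eqref{eq:count}, the other indices contribute at most $2CR^{2CD}\log R$ to the height. This is less than $h/2$ for large $h$, because $R^{2CD}\le h^{1-1/s}$. Thus
\[
\sum_{i\in I'}\log|G_i|\ge h/2.
\]

Let $i\in I'$. For $h$ large we have $|G_i|>C$, so $G_i$ has a quotient $S_i$ satisfying~\eqref{eq:admissible}, with parameter $q_i\ge|G_i|^{1/C}\ge R^2$. Let $w\ne w'$ be in the support of $A$. By Theorem~\ref{thm:C}\,(3), the image of $\rho_i(w^{-1}w')$ in $S_i$ is trivial with probability at most $c(C)sq_i^{-1/2}$. Together with~\eqref{eq:admissible}, this gives, for $h$ large,
\[
\frac{|\EE\,\chi_i(\rho_i(w^{-1}w'))|}{\chi_i(1)}\le(c(C)s+C)\,q_i^{-1/2}\le q_i^{-1/3}\le|G_i|^{-1/(3C)}.
\]
The factors with $i\notin I'$ have modulus at most $1$. Hence the terms with $w\ne w'$ in~\eqref{eq:trace} contribute at most
\[
\|A\|_1^2\,e^{-h/(6C)}\le\exp\Big(4(5000\alpha)^sh-\frac h{6C}\Big)=e^{-h/(12C)}.
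\]
Any $\gamma<\min(2(\alpha/2)^s,1/(12C))$ is suitable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
Fix an integer $\ell$ with $\ell\gamma\ge D+4$, and let $n\ge2s\ell$.

\smallskip
\emph{Step 1.-- There are constants $\eps_0,h_0>0$ such that, for every $H\ge h_0$,}
\begin{equation}\label{eq:high}
\PP\big(\kappa(\rho,\pi)<\eps_0\text{ for some }\pi\text{ with }h(\pi)\ge H\big)\le12\,e^{-H}.
\end{equation}

Fix $\pi$, of large height $h$. Split the first $2s\ell$ generators into $\ell$ groups of $2s$. Each group defines a copy of the random operator $B$; call these independent copies $B_1,\dots,B_\ell$. The law of $\rho$ is invariant under conjugation by $G$. By Schur's lemma, $\EE(B_jB_j^*)$ is therefore a scalar, which is at most $e^{-\gamma h}$ by Lemma~\ref{lem:trace}. Integrating successively over $B_\ell,\dots,B_1$, we find
\[
\EE\|B_1\cdots B_\ell\|_\HS^2\le e^{-\ell\gamma h}\dim(\pi)\le e^{-(D+4)h}\dim(\pi).
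\]

Let $\eps_0$ and $R_0$ be given by Theorem~\ref{thm:C}\,(2) for $\eta=1/(2\ell)$. Choose $h_0$ so that, for $h\ge h_0$, Lemma~\ref{lem:trace} applies and $R\ge R_0$. If $\kappa(\rho,\pi)<\eps_0$, there is a unit vector $v$ with $\|B_jv-v\|\le1/(2\ell)$ for all $j$. Since the $B_j$ are contractions, $\|B_1\cdots B_\ell v\|\ge1/2$. By Markov's inequality,
\[
\PP(\kappa(\rho,\pi)<\eps_0)\le4\,e^{-(D+4)h}\dim(\pi).
\]
Summing over $\pi$ and using~\eqref{eq:zeta}, we obtain~\eqref{eq:high}.

\smallskip
\emph{Step 2.-- Assertions {\rm (2)} and {\rm (3)}.}
Let $\eps\le\eps_1:=\min(\eps_0,e^{-h_0})$, and set $H=\log(1/\eps)$. A non-trivial irreducible representation $\pi$ of height less than $H$ factors through the group $\prod_{i\in I(\pi)}G_i$, whose order is less than $1/\eps$. If $\rho\in\Epi(\F_n;G)$, every element of this group is the image of a word of length less than $1/\eps$. Every unit vector is moved by at least $1$ by some element of the group, because its average over the group is zero. Hence $\kappa(\rho,\pi)\ge\eps$. Together with~\eqref{eq:high}, this proves~(2) with $c_0=12/\eps_1$; for $\eps>\eps_1$ there is nothing to prove.

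If all factors have order at least $x\ge e^{h_0}$, every non-trivial $\pi$ has height at least $\log x$. So~(3) follows from~\eqref{eq:high}. For $x<e^{h_0}$ it is trivial.

\smallskip
\emph{Step 3.-- Assertion {\rm (1)}.}
Fix $H\ge h_0$ with $12e^{-H}\le1/4$. Let $G_0$ be the product of the factors of order less than $e^H$. By~\eqref{eq:count}, its order is at most a constant $M$. The probability that $n$ random elements lie in a proper subgroup of $G_0$ is at most $2^{M-n}$. Set $n_0=\max(2s\ell,M+2)$.

For $n\ge n_0$, with probability at least $1/2$, the homomorphism $\rho$ surjects onto $G_0$ and avoids the event in~\eqref{eq:high}. In that case no non-trivial irreducible representation of $G$ has a non-zero $\rho(\F_n)$-invariant vector. By the Peter--Weyl theorem, $\rho(\F_n)$ is dense. The second part of~(1) follows from~(2) by letting $\eps\to0$. \qed

\section{Applications}\label{par:applications}

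\subsection{Proof of Theorem~\ref{thm:A}}
Let $G=\prod S_i$ be a topologically $d$-generated product of simple groups of Lie type. A given simple group $S$ occurs at most $|S|^d$ times, because its occurrences yield distinct homomorphisms $\F_d\to S$. A simple group of Lie type is determined by its family, its rank and its field, so there are at most $x^3$ such groups of order $\le x$. Therefore
\begin{equation}\label{eq:count2}
\mathrm{card}\{i\;;\;|S_i|\le x\}\le x^{d+3},
\end{equation}
whatever the ranks. If the ranks are at most $r$, we conclude with Example~\ref{eg:simple} and Theorem~\ref{thm:general}.

\subsection{Proof of Theorem~\ref{thm:B}}
The ring $\Lambda$ has at most $q^e$ homomorphisms to $\Fq$, hence at most $x^{e+1}$ maximal ideals of index $\le x$. Since $|\SL_m(\Lambda/\mm^k)|\ge|\Lambda/\mm|$, Condition~\eqref{eq:count} holds with $D=e+1$. We conclude with Example~\ref{eg:ring} and Theorem~\ref{thm:general}.

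\subsection{Factors of arbitrary rank}
Kassabov, Lubotzky and Nikolov~\cite{KLN} proved that the finite simple groups can be made into expanders uniformly, except for the Suzuki groups, which were added in~\cite{BGT}. For groups of Lie type, we extend this to arbitrary products.

\begin{cor}
For every $d$, there are $n$ and $\eps>0$ such that every topologically $d$-generated Cartesian product $G$ of finite simple groups of Lie type admits a homomorphism $\rho\colon\F_n\to G$ with $\kappa(\rho)\ge\eps$.
\end{cor}

The new ingredient is Theorem~\ref{thm:A}, which handles the factors of small rank. For those of large rank we follow~\cite{Kassabov,KLN}, using two known results.
\begin{enumerate}[\rm (a)]
\item There is an integer $M$ such that every finite simple group of Lie type of rank $>M$ is a product of $M$ subgroups, all of which are homomorphic images of one group $\SL_{3k}(F)$, for some $k\ge1$ and some finite field $F$ (Nikolov~\cite{Nikolov}, together with~\cite{Kassabov,KLN}).
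\item If $\mathcal R$ is a finitely generated unital associative ring, the elementary group $\mathsf{EL}_3(\mathcal R)$ has property~(T) (Ershov and Jaikin-Zapirain~\cite{EJ}).
\end{enumerate}

\begin{proof}
Write $G=G'\times G''$, where $G'$ collects the factors of rank $\le M$. It suffices to treat $G'$ and $G''$ separately and to concatenate the two tuples. Indeed, an irreducible representation of $G$ restricts on each of them to a multiple of an irreducible one, and passing to a multiple divides $\kappa(\rho,\pi)$ by at most $\sqrt n$. For $G'$, apply Assertions~(1) and~(2) of Theorem~\ref{thm:A}, with $c_0\eps<1/2$.

To each factor $S_i$ of $G''$, attach a pair $(k_i,F_i)$ as in~(a). Then $|S_i|\le|F_i|^{9Mk_i^2}$. By~\eqref{eq:count2}, a given pair $(k,F)$ occurs at most $|F|^{Ek^2}$ times, where $E=9M(d+3)$.

Let $\mathcal R$ be the free ring on $E+3$ generators. The ring $\mathrm{Mat}_k(F)$ is generated by three elements: a cyclic permutation matrix, the matrix $E_{11}$, and a scalar that generates $F$. Send the first three generators of $\mathcal R$ to these elements, and the others anywhere. We get $|F|^{Ek^2}$ surjections, with pairwise distinct maximal kernels. By the Chinese remainder theorem, $\mathcal R$ has a dense image in $\prod_i\mathrm{Mat}_{k_i}(F_i)$. Hence $\Gamma=\mathsf{EL}_3(\mathcal R)$ has a dense image in $\prod_i\SL_{3k_i}(F_i)$.

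Consequently $G''=H_1\cdots H_M$, where each $H_j$ is the closure of a homomorphic image of $\Gamma$. Fix a finite generating set of $\Gamma$, with Kazhdan constant $\kappa_0>0$; this depends only on $d$. A unit vector moved by at most $\eps$ under the $M$ images of this set is moved by at most $2\eps/\kappa_0$ under each $H_j$, hence by at most $2M\eps/\kappa_0$ under $G''$. In a non-trivial irreducible representation, this forces $\eps\ge\kappa_0/(2M)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms 5 (1994).

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$}, Ann. of Math. 167 (2008).

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. 179 (2010).

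\bibitem{BV} J. Bourgain and P. Varj\'u, \emph{Expansion in $\mathrm{SL}_d(\mathbb Z/q\mathbb Z)$, $q$ arbitrary}, Invent. Math. 188 (2012).

\bibitem{Bozejko} M. Bo\.zejko, \emph{Positive-definite kernels, length functions on groups and a noncommutative von Neumann inequality}, Studia Math. 95 (1989).

\bibitem{BST} H. Bradford, J. Schneider and A. Thom, \emph{The length of mixed identities for finite groups}, preprint (2023).

\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{Suzuki groups as expanders}, Groups Geom. Dyn. 5 (2011).

\bibitem{CDM} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Rigidity of the dynamics of $\Aut(\F_n)$ on representations into a compact group}, arXiv:2603.09456.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).

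\bibitem{Fisher} D. Fisher, \emph{$\mathrm{Out}(F_n)$ and the spectral gap conjecture}, Int. Math. Res. Not. (2006).

\bibitem{GJS} A. Gamburd, D. Jakobson and P. Sarnak, \emph{Spectra of elements in the group ring of $\mathrm{SU}(2)$}, J. Eur. Math. Soc. 1 (1999).

\bibitem{Gluck} D. Gluck, \emph{Character value estimates for non-semisimple elements}, Pacific J. Math. 155 (1992).

\bibitem{Jezernik} U. Jezernik, \emph{Representation and abelianization growth, particularly along expanding sequences}, arXiv:2610.37399.

\bibitem{Kassabov} M. Kassabov, \emph{Universal lattices and unbounded rank expanders}, Invent. Math. 170 (2007).

\bibitem{KLN} M. Kassabov, A. Lubotzky and N. Nikolov, \emph{Finite simple groups as expanders}, Proc. Natl. Acad. Sci. USA 103 (2006).

\bibitem{Kesten} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem{LS} A. Lubotzky and Y. Shomroni, \emph{Expansion in powers of simple groups of Lie type}, arXiv:2611.21492.

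\bibitem{LW} A. Lubotzky and B. Weiss, \emph{Groups and expanders}, in Expanding Graphs, DIMACS Ser. 10, Amer. Math. Soc. (1993).

\bibitem{MT} G. Malle and D. Testerman, \emph{Linear Algebraic Groups and Finite Groups of Lie Type}, Cambridge Univ. Press (2011).

\bibitem{Nikolov} N. Nikolov, \emph{A product decomposition for the classical quasisimple groups}, J. Group Theory 10 (2007).

\bibitem{PS} O. Pikhurko and K. Sakamoto, \emph{A zero-one law for the spectral gap property of pairs in $\mathrm{SU}(2)$}, arXiv:2603.17869.

\bibitem{Sabatini} L. Sabatini, \emph{Cayley graphs of quasirandom groups}, arXiv:2606.03801.

\bibitem{SG} A. Salehi Golsefidy, \emph{Super-approximation, II: the $p$-adic case and the case of bounded powers of square-free integers}, J. Eur. Math. Soc. 21 (2019).

\bibitem{SGS} A. Salehi Golsefidy and S. Srinivas, \emph{Random walks on direct products of groups}, J. Eur. Math. Soc.

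\bibitem{SGV} A. Salehi Golsefidy and P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. 22 (2012).

\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem{Varju} P. Varj\'u, \emph{Expansion in $\mathrm{SL}_d(\mathcal O_K/I)$, $I$ square-free}, J. Eur. Math. Soc. 14 (2012).

\end{thebibliography}

\end{document}
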